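\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{tikz-cd}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{oss}[theorem]{Remark}
\newtheorem{es}[theorem]{Example}

\newcommand{\h}{\hbar}
\newcommand{\z}{|0\rangle}
\newcommand{\del}{\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Dd}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Zhu}{Zhu}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Specm}{Specm}

\title{\textbf{\large ZHU ALGEBRAS AND ASSOCIATED VARIETIES\\ OF VERTEX ALGEBRAS}}
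\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that the Zhu functor commutes with the classical limit up to nilpotent elements. For every non-negatively graded, finitely strongly generated vertex algebra, the surjection from the $C_2$-algebra onto the associated graded of the Zhu algebra has nilpotent kernel. The associated variety of the vertex algebra is therefore the variety of its Zhu algebra. This proves a conjecture of Arakawa, and shows that it needs neither simplicity nor a conformal vector. The proof obtains the $\h$-deformed relations of the Zhu algebra from thermal averages on a module attached to a point of the associated variety. Its main ingredient is an energy bound with only logarithmic losses, which holds without any unitarity assumption.
\end{abstract}

\section{Introduction}

In \cite{Zhu}, Zhu attached two algebras to a vertex operator algebra (VOA) $V$. The first is the associative algebra $\Zhu(V)$, whose simple modules classify the simple positive energy representations of $V$. The second is the Poisson algebra $R_V=V/V_{(-2)}V$. The variety $X_V=\Specm R_V$ is the \emph{associated variety} of $V$ \cite{Ara12}, and $V$ is \emph{$C_2$-cofinite} if $R_V$ is finite-dimensional. Castellan's formalism of $\h$-vertex algebras \cite{Cas}, which builds on Huang's change of variables \cite{Hua}, presents these algebras as the fibres at $\h=1$ and $\h=0$ of a single family:
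\begin{equation}\label{eq:family}
 \Zhu_\h(V)=V[\h]\big/\CC[\h]\,(V\circ_\h V),\qquad
 a\circ_\h b=\Res_x\frac{\h^2e^{\h x}}{(e^{\h x}-1)^2}\,Y(a,x)b .
\end{equation}
The family is defined for every vertex algebra. If $V$ is graded, then $R_V$ is the Zhu algebra of the classical limit $\gr V$, and the two paths in the diagram
\begin{equation}\label{eq:diagram}
\begin{tikzcd}
 \text{Poisson vertex algebras}\arrow[d,"\Zhu"'] & \text{Graded vertex algebras}\arrow[l,"\gr"']\arrow[d,"\Zhu"]\\
 \text{Poisson algebras} & \text{Filtered associative algebras}\arrow[l,"\gr"']
\end{tikzcd}
\end{equation}
are related by a surjection of Poisson algebras $\sigma_V\colon R_V\to\gr\Zhu(V)$ \cite{DSK,ALY}.

The chiralization of star-products in \cite{Cas} takes place where \eqref{eq:diagram} commutes. This is the case for freely generated vertex algebras \cite{DSK}, but not in general. For the $E_8$ lattice VOA, the Zhu algebra is $\CC$, while $R_V$ contains a copy of the Lie algebra $E_8$ \cite{GG}. The map $\sigma_V$ has been studied for integrable affine VOAs \cite{GG,FFL}, for parafermions \cite{ALY} and, recently, for classically free VOAs \cite{SZ}. Arakawa \cite{Ara15} conjectured that it induces an isomorphism of varieties for every simple, finitely strongly generated VOA, and he proved this for admissible affine vertex algebras. The difficulty is that one has to produce representations of $V$ out of points of $X_V$.

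We prove the conjecture in a stronger form. Our main results are as follows.
\begin{itemize}
 \item For every $\QQ_{\geq0}$-graded, finitely strongly generated vertex algebra, the kernel of $\sigma_V$ is nilpotent. Hence
 \[ X_V\cong\Specm\gr\Zhu(V) \]
 (Theorem \ref{thm:arakawa}). We do not assume that $V$ is simple or conformal, and we put no condition on $X_V$. In particular, \eqref{eq:diagram} commutes whenever $R_V$ is reduced (Corollary \ref{cor:reduced}).
 \item A version that needs no grading. If $V$ has a good filtration whose associated graded is a finitely generated differential algebra, then the $\h$-torsion of $\Zhu_\h(V)$ maps into the nilradical of $R_V$ (Theorem \ref{thm:main}).
 \item An energy bound for the modes of $V$ on a module attached to an arbitrary point of $X_V$ (Theorem \ref{thm:energy}). The other results are deduced from it.
\end{itemize}
The zero-dimensional case of the first result says that $V$ is $C_2$-cofinite if and only if $\Zhu(V)$ is finite-dimensional. It implies Zhu's conjecture, that rational VOAs are $C_2$-cofinite \cite{Zhu,ABD}, for finitely strongly generated VOAs (Corollary \ref{cor:finite}). We do not settle that conjecture without strong finite generation.

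\subsection{Thermal averages}

The coefficients of $\circ_\h$ are values of the Riemann zeta function, and these are moments of the Bose distribution $1/(e^{x}-1)$. Suppose that an average $\tau$ is cyclic up to a factor $e^{-tn}$ on modes of degree $n$, as is the trace weighted by $e^{-tL_0}$. Then $\tau$ approximately satisfies the relations \eqref{eq:family} when $t\to0$. This is the high temperature limit of Zhu's recursion for trace functions \cite{Zhu}.

A point $\chi\in X_V$ defines a space $E$ of functionals on $V$, on which all the modes act. In general $E$ has no energy grading, because $L_0$ moves $\chi$. It has only a filtration by finite-dimensional subspaces. An inner product splits the filtration and gives an average with the required cyclicity, up to a relative error of order $t$. The error is multiplied by norms of modes, so a bound on these norms that loses an arbitrary power of $1/t$ is of no use. We construct an inner product for which the loss is a power of $\log(1/t)$. To do so, we evaluate correlation functions at the vertices of a large regular polygon. This embeds $E$ in a tensor product, on which each mode acts as a sum of operators on the single factors.

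Several of these ideas have precedents. Equilibrium states are constructed from bounds on the number of states in \cite{BJ}. Polynomial energy bounds are a standard tool for unitary VOAs \cite{CKLW}. Correlation functions at roots of unity are used as states of a spin chain in \cite{CS}. Our Lemma \ref{lem:correlation} is modelled on the correlation inequalities of quantum statistical mechanics \cite[Section 5.3]{BR}. We use no theorem from these four works.

\paragraph{Organization of the paper.} Section \ref{sec:prelim} fixes the definitions and reduces the problem to positively graded vertex algebras. Section \ref{sec:energy} proves the energy bound. Section \ref{sec:variety} derives the main theorem and its consequences. Appendix \ref{app:schatten} lists the matrix inequalities that we need.

\paragraph{Notation.} Vertex algebras are over $\CC$ and purely even. Inner products are Hermitian and positive definite. We write $\NN=\{0,1,2,\dots\}$ and $\ii=\sqrt{-1}$.

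\section{Preliminaries}\label{sec:prelim}

\subsection{Strong generators}

We refer to \cite{FBZ} for the basic theory. The vacuum is $\z$, the translation operator is $\del$, and $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$. The modes satisfy
\begin{equation}\label{eq:commutator}
 [a_{(m)},b_{(n)}]=\sum_{l\geq0}\binom ml (a_{(l)}b)_{(m+n-l)} .
\end{equation}

Let $\Ss\subset V$ be a finite set. A \emph{letter} is a symbol $\xi=a_{(-k)}$ with $a\in\Ss$ and $k\geq1$. A \emph{word} $w$ is a finite, possibly empty, sequence of letters, and the vector $w\z$ is a \emph{monomial}. The set $\Ss$ \emph{strongly generates} $V$ if the monomials span $V$. The modes of a monomial $v=a^1_{(-k_1)}\cdots a^s_{(-k_s)}\z$ are
\begin{equation}\label{eq:modes}
 v_{(n)}=\sum_{\sum_h(n_h+k_h)=n+1}\ \prod_{h=1}^s\binom{-n_h-1}{k_h-1}\ {:}a^1_{(n_1)}\cdots a^s_{(n_s)}{:}\,,
\end{equation}
where the normal ordering places the factors with $n_h\geq0$ on the right.

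\begin{defi}
A vertex algebra is \emph{graded} if $V=\bigoplus_{N\in\QQ_{\geq0}}V_N$, with $\z\in V_0$ and $a_{(n)}V_N\subset V_{N+\Delta_a-n-1}$ for every $a$ of weight $\Delta_a$. We call it \emph{conical} if, in addition, it is strongly generated by finitely many homogeneous elements of positive integer weight.
\end{defi}

In the conical case, the letter $\xi=a_{(-k)}$ has \emph{degree} $d(\xi)=\Delta_a$ and \emph{weight} $|\xi|=\Delta_a+k-1$. Both extend additively to words.

\begin{defi}\label{def:finitetype}
A vertex algebra is \emph{of finite type} if it has a finite set $\Ss$ of strong generators, with degrees $\delta_a\in\QQ_{\geq0}$, such that for $a,b\in\Ss$ and $n\geq0$ the element $a_{(n)}b$ is a linear combination of monomials of total degree less than $\delta_a+\delta_b$.
\end{defi}

\begin{es}\label{es:finitetype}
A graded, finitely strongly generated vertex algebra is of finite type: take homogeneous generators and $\delta_a=\Delta_a$. So is a vertex algebra with a good filtration, in the sense of \cite{Li04,Cas}, whose associated graded is finitely generated as a differential algebra.
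\end{es}

\subsection{The Zhu algebra and the classical limit}

The $(-1)$-product makes $R_V$ a commutative algebra, generated by the image of any set of strong generators. A point of $X_V$ is thus a linear map $\chi\colon V\to\CC$ such that
\begin{equation}\label{eq:point}
 \chi(\z)=1,\qquad \chi(a_{(-1)}b)=\chi(a)\chi(b),\qquad \chi(a_{(-k)}b)=0\quad(k\geq2).
\end{equation}

By $\Zhu(V)$ we mean the fibre of \eqref{eq:family} at $\h=1$. It is an associative algebra under the product $a\ast b=\Res_x\frac{e^x}{e^x-1}Y(a,x)b$ \cite{Hua,Cas}. The function multiplying $Y(a,x)b$ in \eqref{eq:family} equals $\sum_{k\in\ZZ}(x-2\pi\ii k/\h)^{-2}$. Expanding it at $x=0$ gives
\begin{equation}\label{eq:circ}
 a\circ_\h b=a_{(-2)}b+\sum_{l\geq0}c_l\Big(\frac{\h}{2\pi\ii}\Big)^{l+2}a_{(l)}b,\qquad c_l=\big(1+(-1)^l\big)(l+1)\,\zeta(l+2).
\end{equation}

Let $V$ be graded. Its classical limit $\gr V$ is taken with respect to the filtration whose $N$-th term is spanned by the vectors $v^1_{(-k_1)}\cdots v^s_{(-k_s)}\z$ with $k_h\geq1$ and $\sum_h\Delta_{v^h}\leq N$. It is a Poisson vertex algebra, and its quotient by the ideal generated by derivatives is $R_V$ \cite{Li04,Li05,Ara12}. We filter $\Zhu(V)$ by the images of the spaces $\bigoplus_{N'\leq N}V_{N'}$. The elements $a\circ_1b$ and $a\ast b$ differ from $a_{(-2)}b$ and $a_{(-1)}b$ by terms of lower weight. Sending $v\in V_N$ to its class in degree $N$ therefore defines the surjection $\sigma_V\colon R_V\to\gr\Zhu(V)$.

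\begin{oss}\label{oss:original}
For an $\NN$-graded VOA, $\Zhu(V)$ is isomorphic to the algebra originally defined by Zhu \cite{Hua}. The isomorphism is induced by a change of variables operator, which is the identity modulo terms of lower weight. Hence it respects the filtrations and the map $\sigma_V$.
\end{oss}

\begin{defi}
Let $I_V\subset R_V$ be the image of the $\h$-torsion of $\Zhu_\h(V)$. It consists of the classes of the vectors $u(0)$, where $u\in V[\h]$ can be written as a finite sum
\begin{equation}\label{eq:torsion}
 u=\sum_s\h^{m_s}\,a_s\circ_\h b_s,\qquad a_s,b_s\in V,\quad m_s\in\ZZ .
\end{equation}
\end{defi}

\begin{lemma}\label{lem:kernel}
If $V$ is graded, then $\ker\sigma_V\subset I_V$.
\end{lemma}
\begin{proof}
The kernel is graded. If it contains the class of $v\in V_N$, then $v+v'=\sum_sa_s\circ_1b_s$, where $a_s,b_s$ are homogeneous and the components of $v'$ have weight less than $N$. Discard the components whose weight is not in $N+\ZZ$, and multiply the component of weight $N'$ by $\h^{N-N'}$. By \eqref{eq:circ}, the result has the form \eqref{eq:torsion}, with $u(0)=v$.
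\end{proof}

\subsection{Reduction to the conical case}

\begin{prop}\label{prop:reduction}
Suppose that $\chi(I_V)=0$ for every conical $V$ and every $\chi\in X_V$. Then the same holds for every $V$ of finite type.
\end{prop}
\begin{proof}
Put $\Delta_a=m\delta_a+1$, where $m$ is a positive multiple of the denominators of the $\delta_a$, and give $a_{(-k)}$ the weight $\Delta_a+k-1$. Let $W_N$ be the span of the monomials of weight at most $N$. Definition \ref{def:finitetype} involves finitely many monomials, so for large $m$ we have $a_{(n)}b\in W_{\Delta_a+\Delta_b-n-1}$ for all $a,b\in\Ss$ and $n\geq0$.

We claim that $a_{(n)}W_N\subset W_{N+\Delta_a-n-1}$ for $a\in\Ss$. This is clear for $n<0$. For $n\geq0$ we use induction on $N+\Delta_a$. We have $a_{(n)}\z=0$ and
\[ a_{(n)}b_{(-k)}v=b_{(-k)}a_{(n)}v+[a_{(n)},b_{(-k)}]v . \]
By \eqref{eq:commutator} and \eqref{eq:modes}, the commutator is a sum of normally ordered products of modes of generators, whose weights add up to less than $\Delta_a+\Delta_b$. Since $v\in W_{N-\Delta_b-k+1}$, the induction hypothesis applies to every non-negative mode on the right-hand side, and gives the claim. By \eqref{eq:modes} again, $(W_N)_{(n)}W_{N'}\subset W_{N+N'-n-1}$.

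It follows that $\tilde V=\bigoplus_{N\in\NN}W_N\epsilon^N$ is a graded vertex algebra, with products
\[ (a\epsilon^N)_{(n)}(b\epsilon^{N'})=(a_{(n)}b)\,\epsilon^{N+N'-n-1}. \]
It is conical, with generators $\z\epsilon$ and $a\epsilon^{\Delta_a}$ for $a\in\Ss$. Setting $\epsilon=1$ is a homomorphism $\tilde V\to V$, so $\chi\in X_V$ pulls back to a point $\tilde\chi\in X_{\tilde V}$. By \eqref{eq:circ}, $(a\epsilon^N)\circ_\h(b\epsilon^{N'})=\epsilon^{N+N'+1}a\circ_{\h/\epsilon}b$. Hence, if $u$ is as in \eqref{eq:torsion} and $N$ is large, then $\tilde u=\epsilon^Nu(\h/\epsilon)$ lies in $\tilde V[\h]$ and has the form \eqref{eq:torsion}. Thus $\chi(u(0))=\tilde\chi(\tilde u(0))=0$.
\end{proof}

\section{Energy bounds}\label{sec:energy}

In this section $V$ is conical, $\Ss$ is a set of generators as in the definition, $D\geq1$ is an upper bound for their weights, and $\chi$ is a point of $X_V$. We write $v_n$ for the transpose of $v_{(n)}$, so that $v_n\psi=\psi\circ v_{(n)}$ for $\psi\in V^*$.

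\subsection{The module attached to a point}

For $v\in V$ put $\bar v=v-\chi(v)\z$. Then $\bar v_{(n)}=v_{(n)}$ unless $n=-1$.

\begin{defi}
For $j\in\ZZ$, let $G^j$ be the span of the vectors $\bar a^1_{(-k_1)}\cdots\bar a^s_{(-k_s)}\z$ with $s\geq0$, $a^h\in\Ss$, $k_h\geq1$ and $\sum_hk_h\geq j$. Set
\[ E_j=(V/G^{j+1})^*\subset V^*,\qquad E=\bigcup_jE_j . \]
\end{defi}

We have $G^0=V$ and, by \eqref{eq:point}, $G^1=\ker\chi$. So $E_j=0$ for $j<0$, and $E_0=\CC\chi$.

\begin{lemma}\label{lem:level}
Let $v\in V$.
\begin{enumerate}[(i)]
 \item $v_nE_j\subset E_{j+n+1}$ for all $n\in\ZZ$.
 \item $\bar v_{-n}E_j\subset E_{j-n}$ for all $n\geq1$.
 \item The series $Z=\sum_jq^j\dim E_j$ converges for $0<q<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show that $v_{(n)}G^j\subset G^{j-n-1}$ for all $n$, and that $\bar v_{(-n)}G^j\subset G^{j+n}$ for $n\geq1$. We use induction on the length $s$ of a spanning vector, for all $v$ and $n$ at once. On $\z$, both statements follow from $\del G^j\subset G^{j+1}$ and $\bar v\in G^1$. The inductive step follows from
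\[ [v_{(n)},\bar a_{(-k)}]=\sum_{l\geq0}\binom nl(v_{(l)}a)_{(n-k-l)} . \]
For the second statement, note that $n-k-l\leq-2$ when $n<0$, so $v_{(l)}a$ can be replaced by $\overline{v_{(l)}a}$. This proves (i) and (ii).

Since $\gr V$ is commutative, ordered monomials span $V$. Hence $\sum_Nx^N\dim V_N$ is dominated by $\prod_\xi(1-x^{|\xi|})^{-1}$, which converges for $0<x<1$. Now $V/G^{j+1}$ is spanned by vectors of weight at most $Dj$, and (iii) follows.
\end{proof}

From now on $M$ is a large integer, and
\begin{equation}\label{eq:parameters}
 \ell=(\log M)^3,\qquad r=\ell M,\qquad t=\ell/M,\qquad q=e^{-t}.
\end{equation}
Given an inner product on $E$ and a linear map $S$ from $E$ to an inner product space, we put
\begin{equation}\label{eq:norm}
 \|S\|^2=\frac1Z\sum_{j\geq0}q^j\,\big\|S|_{E_j}\big\|_{\mathrm{HS}}^2\in[0,\infty],
\end{equation}
where HS stands for the Hilbert--Schmidt norm.

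\begin{theorem}[Energy bound]\label{thm:energy}
One can choose an inner product on $E$ for each large $M$ so that, for every $v\in V$,
\[ \limsup_{M\to\infty}\ \sum_{n\in\ZZ}\min(1,q^{n/2})\,r^{-2n-2}\,\|v_n\|^2<\infty . \]
\end{theorem}

The proof occupies the rest of the section. The symbol $C$ denotes constants, which may change from line to line. They may depend on $V$, $\Ss$, $\chi$, on fixed elements of $V$ and on the exponent $K$ below. They never depend on $M$, on weights and levels, or on the indices of the modes. Estimates involving $M$ hold for all $M$ above a threshold with the same dependence.

\subsection{Polynomial bounds}

We first put an inner product on the graded dual of $V$. It matters that, for a generator, the same exponent $\Delta_a$ occurs in both parts of the next statement.

\begin{prop}\label{prop:site}
There are inner products on the spaces $V_N^*$ and an integer $A\geq1$ with the following properties, where $\rho_N=(N+2)^A$.
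\begin{enumerate}[(i)]
 \item For $N>0$ and $\phi\in V_N^*$, we have $|\phi|^2\leq\sum_\xi\rho_N^{-2d(\xi)}|\phi\circ\xi|^2$, where $\xi$ runs over the letters.
 \item For every homogeneous $v\in V$ there is $d_v\geq1$ such that each map $v_n\colon V_N^*\to V_{N'}^*$ has norm at most $C^{1+|n|}\min(\rho_N,\rho_{N'})^{d_v}$. For $a\in\Ss$ one can take $d_a=\Delta_a$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\rho\geq1$ define a Hilbert norm on $V_N^*$ by $|\phi|_\rho^2=\sum_w\rho^{-2d(w)}|\phi(w\z)|^2$, where $w$ runs over the finitely many words of weight $N$. Separating the first letter gives
\begin{equation}\label{eq:recursion}
 |\phi|_\rho^2=|\phi(\z)|^2+\sum_\xi\rho^{-2d(\xi)}|\phi\circ\xi|_\rho^2 .
\end{equation}
Give $V_N$ the dual norm. By \eqref{eq:recursion}, a letter $\xi$ has operator norm at most $\rho^{d(\xi)}$. For $\nu\in\NN$, let $B(\nu)$ be the largest norm of $\rho^{-\Delta_a}a_{(n)}|_{V_N}$, over $a\in\Ss$, $n\geq0$ and $N+\Delta_a\leq\nu$. Thus $B(0)=0$. In this proof, constants are independent of $\rho$.

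Suppose that $B(\nu)\leq1$. Let $v$ be homogeneous, and consider $v_{(n)}\colon V_N\to V_{N'}$ with $N+\Delta_v\leq\nu$ and $N'\leq\nu$. Write $v$ as a combination of monomials and apply \eqref{eq:modes}. Only terms with all $|n_h|\leq\nu$ contribute. In each of them, the non-negative modes act first and are covered by the definition of $B(\nu)$. Therefore
\begin{equation}\label{eq:composite}
 v_{(n)}\colon V_N\to V_{N'}\quad\text{has norm at most}\quad C(\nu+1)^C\rho^{\Delta_v}.
\end{equation}

Now let $a\in\Ss$ and $n\geq0$, with $N+\Delta_a=\nu+1$. We may assume that $N>0$ and $n\leq\nu$, since otherwise $a_{(n)}V_N=0$. For $\phi\in V_{\nu-n}^*$, equation \eqref{eq:recursion} gives
\[
 |\phi\circ a_{(n)}|_\rho\leq\Big(\sum_{|\xi|\leq N}\rho^{-2d(\xi)}|\phi\circ\xi\circ a_{(n)}|^2_\rho\Big)^{1/2}+\sum_{|\xi|\leq N}\rho^{-d(\xi)}\big|\phi\circ[a_{(n)},\xi]\big|_\rho .
\]
The first term is at most $B(\nu)\rho^{\Delta_a}|\phi|_\rho$. For $\xi=b_{(-k)}$, the commutator acts on $V_{N-|\xi|}$. By \eqref{eq:commutator}, it is a combination of modes of the finitely many elements $a_{(l)}b$, whose weights are at most $\Delta_a+\Delta_b-1$. So \eqref{eq:composite} applies, and the second term is at most $C(\nu+1)^C\rho^{\Delta_a-1}|\phi|_\rho$. We have shown that
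\[ B(\nu)\leq1\quad\Longrightarrow\quad B(\nu+1)\leq B(\nu)+C(\nu+1)^C/\rho . \]
Hence there is an integer $A\geq1$ such that $B(\nu)\leq1$ whenever $\rho\geq\rho_\nu=(\nu+2)^A$.

Define $|\phi|=|\phi|_{\rho_N}$ on $V_N^*$. A word of weight $N$ has degree at most $N$. So for $\nu\geq N$,
\begin{equation}\label{eq:compare}
 |\phi|_{\rho_\nu}\leq|\phi|\leq(\rho_\nu/\rho_N)^N|\phi|_{\rho_\nu}\leq e^{A(\nu-N)}|\phi|_{\rho_\nu},\qquad \rho_\nu\leq(1+\nu-N)^A\rho_N .
\end{equation}
Part (i) follows from \eqref{eq:recursion} and the first of these inequalities. For (ii), take $\nu=\max(N,N')+\Delta_v$ and $\rho=\rho_\nu$. With respect to $|\cdot|_\rho$, the norm of $v_n$ is bounded by \eqref{eq:composite}, and by $\rho^{\Delta_v}$ if $v\in\Ss$. Since $\nu-\min(N,N')\leq|n|+2\Delta_v+1$, the result follows from \eqref{eq:compare}.
\end{proof}

\subsection{Correlation functions at roots of unity}

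Let $\eta=e^{2\pi\ii/M}$. For $i\in\ZZ/M$, put $z_i=r\eta^i$ and let $\gamma_i$ be the circle $|z-z_i|=\ell$. Write $\langle i\rangle$ for the larger of $1$ and the distance from $i$ to $M\ZZ$, and let $P(z)=(z/r)^M-1$. Then
\begin{equation}\label{eq:geometry}
\begin{gathered}
 |z-z_{i'}|\geq\ell\langle i-i'\rangle\quad\text{and}\quad|P(z)|\geq\tfrac14\qquad\text{on }\gamma_i,\\
 |z/r|^M\leq e\quad\text{and}\quad|P(z)|\leq2\qquad\text{on and inside }\gamma_i .
\end{gathered}
\end{equation}
Indeed, $|z_i-z_{i'}|\geq4\ell\langle i-i'\rangle$ for $i\neq i'$, and $|P(z)-x|\leq e-2$ for $z=z_i(1+x/M)$ with $|x|\leq1$.

For a series $f=\sum_{n\leq n_0}f_nz^n$, the operator $v[f]=\sum_nf_nv_n$ is well defined on $E$. By Lemma \ref{lem:level},
\begin{equation}\label{eq:lowering}
 \big(v[f]-f_{-1}\chi(v)\big)E_j\subset E_{j-n}\qquad\text{if }f=O(z^{-n})\text{ with }n\geq1 .
\end{equation}
For $f\in\CC[z,P^{-1}]$, we define $v[f]$ through the expansion at infinity. We also expand $f=\sum_nf_{i,n}(z-z_i)^n$ at $z_i$, and put
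\[ v^i[f]=\sum_nf_{i,n}\,v^i_n,\qquad |f|_i=\max_{\gamma_i}|f| . \]
Here $v^i_n$ acts on $(V^{\otimes M})^*$ as the transpose of $v_{(n)}$ on the $i$-th factor. Cauchy's inequality gives $|f_{i,n}|\leq\ell^{-n}|f|_i$.

\begin{lemma}\label{lem:ward}
There is an injective linear map $\iota\colon E\to(V^{\otimes M})^*$ such that $\iota\circ v[f]=\sum_iv^i[f]\circ\iota$ for all $v\in V$ and $f\in\CC[z,P^{-1}]$.
\end{lemma}
\begin{proof}
Let $\psi\in E_j$ and consider $\psi(Y(b^1,x_1)\cdots Y(b^s,x_s)\z)$. By locality and the vacuum axiom, it becomes a power series after multiplication by a power of $\prod_{h<h'}(x_h-x_{h'})$. By Lemma \ref{lem:level}(i), its terms have total degree at most $j$. So it is the expansion of a rational function, with poles only on the diagonals. Let $\iota\psi$ be the multilinear form given by its value when $s=M$ and $x_i=z_i$. If all the arguments but $b^1$ are $\z$, this value is $\psi(e^{z_1\del}b^1)$. Since $\del$ is nilpotent on $V/G^{j+1}$, the map $\iota$ is injective.

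Insert one more field $Y(v,z)$. We obtain a rational function of $z$, whose finite poles are among the $z_i$. Its expansion at infinity is $\sum_n\iota(v_n\psi)z^{-n-1}$. By locality and associativity \cite[Section 4.5]{FBZ}, its expansion at $z_i$ is $\sum_n(v^i_n\iota\psi)(z-z_i)^{-n-1}$. Multiply by $f$ and apply the residue theorem.
\end{proof}

A functional $\Psi$ on $V^{\otimes M}$ has components $\Psi_{\mathbf N}\in\bigotimes_iV_{N_i}^*$, indexed by $\mathbf N\in\NN^M$. We give these spaces the tensor product inner products. Let $\Dd$ be the space of those $\Psi$ for which $|\Psi_{\mathbf N}|$ decreases faster than any power of $\sum_iN_i$, with norm $|\Psi|^2=\sum_{\mathbf N}|\Psi_{\mathbf N}|^2$. Let $\Lambda_i$ be the operator that multiplies $\Psi_{\mathbf N}$ by $\rho_{N_i}$.

Let $v$ be homogeneous. Since $\ell$ is large, Proposition \ref{prop:site}(ii) and \eqref{eq:compare} show that $v^i[f]$ and its adjoint preserve $\Dd$. If $f$ has a pole of order at most $m\geq0$ at $z_i$, summing a geometric series gives
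\begin{equation}\label{eq:local}
 |v^i[f]\Psi|,\ \ |v^i[f]^*\Psi|\ \leq\ C(C\ell)^m\,|f|_i\,|\Lambda_i^{d_v}\Psi| .
\end{equation}
Operators on different factors commute.

We shall use Lemma \ref{lem:ward} twice in the following form. If $a\in\Ss$, $k\geq1$ and $f=(z-z_i)^{-k}$, then
\begin{equation}\label{eq:peel}
 a^i_{-k}\circ\iota=\iota\circ a[f]-\sum_{i'\neq i}a^{i'}[f]\circ\iota,\qquad \sum_{i'\neq i}|f|_{i'}\leq C\ell^{-k}\log M .
\end{equation}

\begin{lemma}\label{lem:finite}
For large $M$, the image of $\iota$ lies in $\Dd$.
\end{lemma}
\begin{proof}
Fix $j$ and any norm on $E_j$. Let $\beta_s$ be the maximum of $|(\iota\psi)_{\mathbf N}|$ over $\psi$ in the unit ball and $\sum_iN_i=s$, with $\beta_s=0$ for $s<0$. Let $s>0$ and let $N_i$ be the largest entry of $\mathbf N$, so that $N_i\geq s/M$. We apply Proposition \ref{prop:site}(i) to the $i$-th factor, and then \eqref{eq:peel} to each letter $a_{(-k)}$.

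The operator $a[f]$ preserves $E_j$, and vanishes on it if $k>j+1$. In the remaining terms, a mode $a^{i'}_n$ with $n\geq0$ acts on a component of $\iota\psi$ of total weight $s-k-n$. Since $N_{i'}\leq N_i$, its norm is at most $C^{1+n}\rho_{N_i}^{\Delta_a}$. The power of $\rho_{N_i}$ cancels against the one in Proposition \ref{prop:site}(i). Therefore
\[
 \beta_s\leq\frac{C'}{s}\sum_{h=1}^{j+D}\beta_{s-h}+\log M\sum_{h\geq1}(C/\ell)^h\beta_{s-h},
\]
where $C'$ may depend on $j$ and $M$. For large $M$ we have $\log M\sum_{h\geq1}(2C/\ell)^h\leq\frac12$. Then $2^s\beta_s\leq\max_{s'<s}2^{s'}\beta_{s'}$ for all large $s$, so $2^s\beta_s$ is bounded.
\end{proof}

We identify $E$ with its image in $\Dd$. This defines the inner product of Theorem \ref{thm:energy}.

\subsection{Moment estimates}

Fix $J\in\NN$. For a linear map $S\colon E\to\Dd$ and $p\geq2$, put
\begin{equation}\label{eq:pnorm}
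 \|S\|_p^p=\frac1Z\sum_{j=0}^Jq^j\Tr\big|S|_{E_j}\big|^p ,
\end{equation}
where $|T|=(T^*T)^{1/2}$. These quantities are finite, and $\|1\|_p\leq1$. Their properties are listed in Lemma \ref{lem:schatten}. All our estimates will be uniform in $J$, and $\|S\|_2$ increases to $\|S\|$ as $J\to\infty$.

\begin{lemma}\label{lem:correlation}
Let $v$ be homogeneous. Let $f\in\CC[z,P^{-1}]$ have poles of order at most $m$, and assume that $f=O(z^{-n})$ at infinity, with $n\geq1$. Then
\[
 \big\|v[f]-f_{-1}\chi(v)\big\|_p\leq C(C\ell)^m\left(\frac{\sum_i|f|_i^2}{e^{2nt/p}-1}\right)^{1/2}\max_i\|\Lambda_i^{d_v}\|_p .
\]
\end{lemma}
\begin{proof}
Consider the operator $T=\sum_iv^i[f]-f_{-1}\chi(v)$ on $\Dd$. By \eqref{eq:lowering}, it maps $E_j$ to $E_{j-n}$. The adjoint of this map is $T^*|_{E_{j-n}}$ followed by the orthogonal projection onto $E_j$. Hence $\Tr|T|_{E_j}|^p\leq\Tr|T^*|_{E_{j-n}}|^p$, and so
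\[ \|T\|_p^p\leq q^n\|T^*\|_p^p . \]
On the other hand, $[T,T^*]=\sum_i[v^i[f],v^i[f]^*]$, because different factors commute. Thus $|T^*\Psi|^2\leq|T\Psi|^2+\sum_i|v^i[f]^*\Psi|^2$. By Lemma \ref{lem:schatten}(iii),
\[ e^{2nt/p}\|T\|_p^2\leq\|T^*\|_p^2\leq\|T\|_p^2+\sum_i\|v^i[f]^*\|_p^2 . \]
Subtract $\|T\|_p^2$ and use \eqref{eq:local}.
\end{proof}

Lemma \ref{lem:correlation} bounds the negative modes in terms of the $\Lambda_i$, while Proposition \ref{prop:site}(i) bounds the $\Lambda_i$ in terms of the negative modes. We now combine them.

\begin{prop}\label{prop:moments}
For every $K>0$ we have $\max_i\|\Lambda_i^K\|\leq C$ for all large $M$.
\end{prop}
\begin{proof}
Since $\Lambda_i\geq1$, we may assume that $K>D$. Put $\mu=\max_i\|\Lambda_i^K\|_2^{1/K}$. By Lemma \ref{lem:schatten}(iv),
\begin{equation}\label{eq:jensen}
 \|\Lambda_i^d\|_{2K/d}\leq\mu^d\qquad(0<d\leq K).
\end{equation}
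We estimate $\|\Lambda_0^K\|_2$. The other factors are treated in the same way, after a rotation of the variable $z$. By Proposition \ref{prop:site}(i), \eqref{eq:compare} and Lemma \ref{lem:schatten}(iii),
\begin{equation}\label{eq:elliptic}
 \|\Lambda_0^K\|_2\leq C+\sum_{a\in\Ss}\sum_{k\geq1}C^k\,\|\Lambda_0^{K-\Delta_a}a^0_{-k}\|_2 .
\end{equation}

Fix $a$ and $k$, and put $\Delta=\Delta_a$, $p=2K/\Delta$ and $f=(z-z_0)^{-k}$. We apply \eqref{eq:peel}. The operator $a[f]$ preserves every $E_j$, so Lemma \ref{lem:schatten}(ii) applies to the first term. For the other terms we use \eqref{eq:local} and the inequality $\Lambda_0^{2K-2\Delta}\Lambda_i^{2\Delta}\leq\Lambda_0^{2K}+\Lambda_i^{2K}$. Together with \eqref{eq:jensen}, this gives
\begin{equation}\label{eq:letter}
 \|\Lambda_0^{K-\Delta}a^0_{-k}\|_2\leq\mu^{K-\Delta}\|a[f]\|_p+C\ell^{-k}(\log M)\,\mu^K .
\end{equation}

Suppose first that $k=1$. Then $f=\sum_\nu g_\nu$, where $\nu$ runs over the powers of $2$ in $[1,M]$ and
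\[ g_\nu=\frac1{rP}\sum_{\nu\leq n<2\nu,\ n\leq M}(z/r)^{M-n}. \]
The function $g_\nu$ has at most simple poles and is $O(z^{-\nu})$. Its coefficient of $z^{-1}$ is $1$ if $\nu=1$, and $0$ otherwise. We can bound the sum either term by term or as a geometric progression. By \eqref{eq:geometry}, this gives $\ell|g_\nu|_i\leq C\min(\nu/M,1/\langle i\rangle)$, and hence $\ell^2\sum_i|g_\nu|_i^2\leq C\nu/M$. Also $e^{2\nu t/p}-1\geq2\nu\ell/(pM)$. There are at most $C\log M$ values of $\nu$, so Lemma \ref{lem:correlation} and \eqref{eq:jensen} give
\begin{equation}\label{eq:kone}
 \|a[f]\|_p\leq|\chi(a)|+C\ell^{-1/2}(\log M)\,\mu^\Delta .
\end{equation}

Suppose now that $k\geq2$. For $0\leq m\leq k$, let $\pi_m$ be the polar part of $P^mf$ at $z_0$. Then $\pi_0=f$, $\pi_k=0$, and $P^mf-\pi_m$ is a polynomial. Thus
\[ f=\sum_{m=1}^kh_m,\qquad h_m=\frac{\pi_{m-1}}{P^{m-1}}-\frac{\pi_m}{P^m}, \]
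where $h_m$ has poles of order at most $m$ and is $O(z^{-(m-1)M-1})$. Cauchy's formula on the circle $|z-z_0|=\ell/2$ shows that $|\pi_m(z)|\leq4^k\ell^{1-k}/|z-z_0|$ for $|z-z_0|\geq\ell$. By \eqref{eq:geometry},
\[ |h_m|_i\leq C^k\ell^{-k}/\langle i\rangle . \]
For $m=1$ we sum \eqref{eq:local} over $i$, and obtain $\|a[h_1]\|_p\leq C^k\ell^{1-k}(\log M)\mu^\Delta$. For $m\geq2$, Lemma \ref{lem:correlation} gives $\|a[h_m]\|_p\leq C^k\ell^{m-k}e^{-(m-1)\ell/p}\mu^\Delta$. Since $\ell e^{-\ell/p}\leq1$ for large $M$,
\begin{equation}\label{eq:ktwo}
 \|a[f]\|_p\leq C^k\ell^{1-k}(\log M)\,\mu^\Delta .
\end{equation}

Substitute \eqref{eq:letter}, \eqref{eq:kone} and \eqref{eq:ktwo} in \eqref{eq:elliptic}. The sum over $k$ converges for large $M$, and we find
\[ \mu^K\leq C+C\sum_{a\in\Ss}\mu^{K-\Delta_a}+C\ell^{-1/2}(\log M)\,\mu^K . \]
By \eqref{eq:parameters}, the coefficient of the last term tends to $0$. Since $\mu$ is finite and every $\Delta_a$ is positive, it follows that $\mu\leq C$. Finally, let $J\to\infty$.
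\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:energy})]
We may assume that $v$ is homogeneous. By Proposition \ref{prop:moments}, $\max_i\|\Lambda_i^{d_v}\|\leq C$. In particular, $\|v^i_k\|\leq C^{1+k}$ for $k\geq0$.

We begin with the modes $v_n$ for $n\geq0$. Lemma \ref{lem:ward} with $f=z^n$ gives
\[ r^{-n-1}v_n=\frac1r\sum_{k\geq0}\binom nkr^{-k}\sum_i\eta^{i(n-k)}v^i_k . \]
Let $n$ range over $sM\leq n<(s+1)M$, with $s\in\NN$. Then $\binom nkr^{-k}\leq((s+1)/\ell)^k/k!$. The norm \eqref{eq:norm} comes from an inner product, so Parseval's identity for $\ZZ/M$ gives
\[ \sum_n\Big\|\sum_i\eta^{i(n-k)}v^i_k\Big\|^2=M\sum_i\|v^i_k\|^2\leq M^2C^{2+2k}. \]
By Minkowski's inequality, $\big(\sum_nr^{-2n-2}\|v_n\|^2\big)^{1/2}\leq C\ell^{-1}e^{C(s+1)/\ell}$. Since $q^{n/2}\leq e^{-s\ell/2}$ in this range, the contribution of all $n\geq0$ is bounded.

We turn to the modes $v_{-n}$ for $n\geq1$. Write $n=sM+n_0$ with $1\leq n_0\leq M$. At infinity,
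\[ (z/r)^{-n}=(z/r)^{M-n_0}(1+P)^{-s-1}=\sum_{m>s}(-1)^{m-s-1}\binom{m-1}s\,g_m,\qquad g_m=\frac{(z/r)^{M-n_0}}{P^m}. \]
The function $g_m$ has poles of order at most $m$, is $O(z^{-(m-1)M-n_0})$, and satisfies $|g_m|_i\leq C^m$. Only finitely many of the $v[g_m]$ are nonzero on each $E_j$. We apply Lemma \ref{lem:correlation} with $p=2$, using
\[ e^{t((m-1)M+n_0)}-1\geq e^{(m-1)\ell}\,\ell n_0/M . \]
Since $r^{n-1}v_{-n}=r^{-1}v[(z/r)^{-n}]$, we get
\[ r^{n-1}\|\bar v_{-n}\|\leq\frac{C}{\sqrt{\ell n_0}}\sum_{m>s}\big(C\ell e^{-\ell/2}\big)^{m-1}\leq\frac{C\,2^{-s}}{\sqrt{\ell n_0}} . \]
The squares add up to at most $C\ell^{-1}\log M$. Replacing $\bar v$ by $v$ changes only the mode $v_{-1}$, by the scalar $\chi(v)$.
\end{proof}

\section{The variety of the Zhu algebra}\label{sec:variety}

\subsection{Thermal averages and the deformed relations}

We keep the setting of Section \ref{sec:energy}, with the inner products of Theorem \ref{thm:energy}. Let $H_j$ be the orthogonal complement of $E_{j-1}$ in $E_j$, so that $\sum_jq^j\dim H_j=(1-q)Z$. An operator $S$ on $E$ has blocks $S_{kj}\colon H_j\to H_k$, and
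\[ \|S\|^2=\frac1{(1-q)Z}\sum_{j,k}q^j\|S_{kj}\|_{\mathrm{HS}}^2 . \]

\begin{defi}
The \emph{thermal average} of $S$ is
\[ \tau(S)=\frac1{(1-q)Z}\sum_jq^j\Tr S_{jj}, \]
whenever the series converges absolutely.
\end{defi}

We have $\tau(1)=1$, and $|\tau(S)|\leq\|S\|$ by the Cauchy--Schwarz inequality. By Lemma \ref{lem:level}(ii),
\begin{equation}\label{eq:exact}
 \tau(v_{-1})=\chi(v),\qquad\tau(v_n)=0\quad(n\leq-2).
\end{equation}
By Theorem \ref{thm:energy}, for fixed $v$ and $n$ we also have
\begin{equation}\label{eq:size}
 \tau(v_n)=O(r^{n+1})\qquad\text{as }M\to\infty .
\end{equation}

\begin{lemma}\label{lem:kms}
Let $n\geq1$ and $c\geq0$ be integers. Let $S$ and $T$ be operators of finite norm with $SE_j\subset E_{j-n+c}$ and $TE_j\subset E_{j+n+c}$ for all $j$. Then $\tau(TS)$ and $\tau(ST)$ are defined, and
\[ \Big|\tau(TS)-\frac{\tau([S,T])}{e^{tn}-1}\Big|\leq\frac Cn\,q^{n/4}\,\|S\|\,\|T\| . \]
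Moreover, the absolute values of the terms of $\tau(TS)$ add up to at most $Cq^{n/2}\|S\|\|T\|$. Here $C$ depends only on $c$.
\end{lemma}
\begin{proof}
Up to the normalizing factor, $\tau(TS)$ and $\tau(ST)$ are the sums of the numbers $\Tr(T_{jk}S_{kj})$ with weights $q^j$ and $q^k$ respectively. These numbers vanish unless $|j-k-n|\leq c$. In that range, $q^j$ and $q^{k+n}$ are at most $Cq^{(j+k+n)/2}$, and their difference is at most $Ct\,q^{(j+k+n)/2}$ in absolute value. The Cauchy--Schwarz inequality gives the assertions on convergence, and
\[ |\tau(TS)-q^n\tau(ST)|\leq Ct\,q^{n/2}\|S\|\,\|T\| . \]
Divide by $1-q^n$, and note that $tn\,q^{n/4}/(1-q^n)$ is bounded.
\end{proof}

For $v\in V$ and $m\in\ZZ$, define
\begin{equation}\label{eq:theta}
 \Theta_M(\h^{-m}v)=\Big(\frac t{2\pi\ii}\Big)^m\tau(v_{m-1}),
\end{equation}
and extend by linearity. Any given element of $V[\h,\h^{-1}]$ lies in the domain of $\Theta_M$ for large $M$.

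\begin{prop}\label{prop:theta}
The functionals $\Theta_M$ have the following properties.
\begin{enumerate}[(i)]
 \item $\Theta_M(u)=\chi(u(0))$ for every $u\in V[\h]$.
 \item $\lim_{M\to\infty}\Theta_M(\h^{-m}a\circ_\h b)=0$ for all $a,b\in V$ and $m\in\ZZ$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (i) is \eqref{eq:exact}. For (ii), fix $a$, $b$ and $m$; the implied constants may depend on them. By \eqref{eq:circ},
\begin{equation}\label{eq:goal}
 \Theta_M(\h^{-m}a\circ_\h b)=\Big(\frac t{2\pi\ii}\Big)^m\Big(\tau\big((a_{(-2)}b)_{m-1}\big)+\sum_{l\geq0}c_l\,t^{-l-2}\,\tau\big((a_{(l)}b)_{m-l-3}\big)\Big),
\end{equation}
and the sum over $l$ is finite. The transpose of the identity $Y(a_{(-2)}b,z)={:}\del_zY(a,z)\,Y(b,z){:}$ gives
\begin{equation}\label{eq:normal}
 (a_{(-2)}b)_{m-1}=\sum_{n\geq1}n\,\big(b_{m+n-2}\,a_{-n-1}-a_{n-1}\,b_{m-n-2}\big).
\end{equation}
By Lemma \ref{lem:level}(i), each product has the form $TS$ of Lemma \ref{lem:kms}, with $c=|m-1|$. The indices of $T$ and $S$ are $n+O(1)$ and $-n+O(1)$, and they add up to $m-3$. For both families of products, Theorem \ref{thm:energy} and the Cauchy--Schwarz inequality therefore give
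\[ \sum_{n\geq1}q^{n/4}\|S\|\,\|T\|=O(r^{m-1}). \]
By the last assertion of Lemma \ref{lem:kms}, we may then apply $\tau$ to \eqref{eq:normal} term by term. The transpose of \eqref{eq:commutator} reads $[b_{k'},a_k]=\sum_l\binom kl(a_{(l)}b)_{k+k'-l}$. Hence Lemma \ref{lem:kms} gives
\begin{equation}\label{eq:bose}
 \tau\big((a_{(-2)}b)_{m-1}\big)=-\sum_{l\geq0}s_l(t)\,\tau\big((a_{(l)}b)_{m-l-3}\big)+O(r^{m-1}),
\end{equation}
where
\[ s_l(t)=\sum_{n\geq1}\frac n{e^{tn}-1}\left(\binom{n-1}l+\binom{-n-1}l\right). \]

For $k\geq1$, the function $x^k/(e^x-1)$ has bounded variation on $(0,\infty)$, and its integral is $k!\,\zeta(k+1)$. Comparing the integral with a Riemann sum, we get
\[ \sum_{n\geq1}\frac{n^k}{e^{tn}-1}=k!\,\zeta(k+1)\,t^{-k-1}+O(t^{-k}). \]
The sum of the two binomial coefficients is a polynomial in $n$ of degree at most $l$, and its coefficient of $n^l$ is $(1+(-1)^l)/l!$. Therefore $s_l(t)=c_l\,t^{-l-2}+O(t^{-l-1})$.

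When we substitute \eqref{eq:bose} in \eqref{eq:goal}, the leading terms cancel. By \eqref{eq:size}, what remains is at most a constant times
\[ t\,(tr)^{m-1}+\sum_lt\,(tr)^{m-l-2}, \]
with finitely many values of $l$. Since $t=(\log M)^3/M$ and $tr=(\log M)^6$, this tends to $0$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $V$ be a vertex algebra of finite type. Then the image $I_V$ of the $\h$-torsion of $\Zhu_\h(V)$ is contained in the nilradical of $R_V$.
\end{theorem}
\begin{proof}
The algebra $R_V$ is finitely generated. By the Nullstellensatz, it suffices to show that $\chi(I_V)=0$ for every $\chi\in X_V$. By Proposition \ref{prop:reduction}, we may assume that $V$ is conical. Let $u\in V[\h]$ be as in \eqref{eq:torsion}. By Proposition \ref{prop:theta}, the number $\Theta_M(u)$ equals $\chi(u(0))$ for every large $M$, and it tends to $0$. Hence $\chi(u(0))=0$.
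\end{proof}

\begin{theorem}\label{thm:arakawa}
Let $V$ be a $\QQ_{\geq0}$-graded, finitely strongly generated vertex algebra. Then the kernel of $\sigma_V\colon R_V\to\gr\Zhu(V)$ is a nilpotent ideal. In particular, $\sigma_V$ induces an isomorphism of Poisson varieties
\[ \Specm\gr\Zhu(V)\cong X_V . \]
\end{theorem}
\begin{proof}
By Example \ref{es:finitetype}, Lemma \ref{lem:kernel} and Theorem \ref{thm:main}, the kernel lies in the nilradical of $R_V$. The nilradical is nilpotent, because $R_V$ is noetherian.
\end{proof}

In view of Remark \ref{oss:original}, Arakawa's conjecture is the case in which $V$ is a simple VOA.

\begin{oss}
The $E_8$ lattice VOA shows that the kernel need not vanish. In the absence of a conformal vector, it is also necessary to use the Zhu algebra \eqref{eq:family}. Take the commutative vertex algebra $V=\CC[x]$, with $\del=0$ and $x$ of weight $1$. Then $R_V=\Zhu(V)=\CC[x]$, whereas Zhu's original formula imposes the relation $\del x+x=0$ and gives $\CC$.
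\end{oss}

\subsection{Star-products and finiteness conditions}

We first return to the diagram \eqref{eq:diagram}.

\begin{cor}\label{cor:reduced}
Let $V$ be a conical vertex algebra.
\begin{enumerate}[(i)]
 \item The algebra $\Zhu(V)$ is nonzero, and its Gelfand--Kirillov dimension is $\dim X_V$.
 \item If $R_V$ is reduced, then $\gr\Zhu(V)\cong\Zhu(\gr V)=R_V$. In this case there is a graded star-product $\star$ on $R_V$ with $(R_V,\star)\cong\Zhu(V)$.
\end{enumerate}
\end{cor}
\begin{proof}
The variety $X_V$ contains the projection onto $V_0$, so it is not empty. The filtration of $\Zhu(V)$ has finite-dimensional terms and a finitely generated associated graded, so $\Zhu(V)$ and $\gr\Zhu(V)$ have the same Gelfand--Kirillov dimension \cite[Chapter 6]{KL}. Now (i) follows from Theorem \ref{thm:arakawa}. If $R_V$ is reduced, the same theorem shows that $\sigma_V$ is injective. A linear splitting of the filtration that preserves the unit then identifies $R_V$ with $\Zhu(V)$, and $\star$ is the pull-back of the product.
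\end{proof}

Thus a reduced graded Poisson algebra that has no graded star-product cannot be the $C_2$-algebra of a conical vertex algebra.

\begin{cor}\label{cor:finite}
For an $\NN$-graded, finitely strongly generated VOA $V$, the following are equivalent:
\begin{enumerate}[(i)]
 \item $V$ is $C_2$-cofinite;
 \item $\Zhu(V)$ is finite-dimensional;
 \item $V$ has at most countably many simple positive energy modules, up to isomorphism.
\end{enumerate}
In particular, if $V$ is rational, then it is $C_2$-cofinite.
\end{cor}
\begin{proof}
Simple positive energy modules, with no condition on the dimension of their graded pieces, correspond to simple $\Zhu(V)$-modules \cite{Zhu,DLM}. So (i) implies (ii), and (ii) implies (iii).

Suppose that (i) fails. Then $\dim X_V>0$, so some homogeneous $a\in V$ defines a function on $X_V$ with infinitely many values. By Theorem \ref{thm:arakawa}, the class of $a$ is transcendental in $\gr\Zhu(V)$, and hence in $\Zhu(V)$. The inverses $(a-c)^{-1}$ that exist, for $c\in\CC$, are then linearly independent. As $\Zhu(V)$ has countable dimension, $a-c$ is non-invertible for uncountably many $c$. The ring $\Zhu(V)$ is noetherian, because its associated graded is, so these elements have no left inverse. Each such $c$ is therefore an eigenvalue of $a$ on some simple module. A simple module has countable dimension, so it accounts for only countably many eigenvalues. Hence (iii) fails.

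Finally, the Zhu algebra of a rational VOA is finite-dimensional \cite{DLM}.
\end{proof}

\begin{oss}
The proof leaves two cases untreated. It uses strong finite generation in Lemma \ref{lem:level}(iii) and Proposition \ref{prop:site}, and we do not know whether every rational VOA has this property. By Corollary \ref{cor:finite}, this is all that remains of Zhu's conjecture for $\NN$-graded VOAs. The proof also uses the positivity of the trace, so it does not apply as it stands to the Zhu algebra \eqref{eq:family} of a vertex superalgebra.
\end{oss}

\appendix

\section{Schatten norms}\label{app:schatten}

Let $T$ be a linear map from a finite-dimensional inner product space to an inner product space. For $p\geq1$, its Schatten norm $(\Tr|T|^p)^{1/p}$ is the $p$-norm of its singular values. Schatten norms satisfy the triangle and H\"older inequalities. They are unchanged by taking adjoints, do not increase under composition with an orthogonal projection, and are monotone on positive operators \cite[Chapters III and IV]{Bha}.

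\begin{lemma}\label{lem:schatten}
The quantities \eqref{eq:pnorm} have the following properties.
\begin{enumerate}[(i)]
 \item $\|S+S'\|_p\leq\|S\|_p+\|S'\|_p$.
 \item If $TE_j\subset E_j$ for all $j$, and $1/p+1/p'=1/2$, then $\|ST\|_2\leq\|S\|_{p'}\|T\|_p$.
 \item If $|S\psi|^2\leq\sum_k|S_k\psi|^2$ for all $\psi\in E$, then $\|S\|_p^2\leq\sum_k\|S_k\|_p^2$.
 \item If $0<d\leq K$, then $\|\Lambda_i^d\|_{2K/d}\leq\|\Lambda_i^K\|_2^{d/K}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) and (ii), apply the corresponding inequality on each $E_j$, and then the Minkowski or H\"older inequality to the weighted sum over $j$. In (iii), the hypothesis says that $|S|_{E_j}|^2\leq\sum_k|S_k|_{E_j}|^2$ as positive operators on $E_j$. The conclusion follows from monotonicity and the triangle inequality for the exponent $p/2\geq1$. For (iv), choose an orthonormal basis of $E_j$ that diagonalizes the form $|\Lambda_i^d\psi|^2$. The singular values of $\Lambda_i^d|_{E_j}$ are the numbers $|\Lambda_i^d\psi|$, for $\psi$ in this basis. Jensen's inequality gives $|\Lambda_i^d\psi|^{2K/d}\leq|\Lambda_i^K\psi|^2$, and we sum over the basis and over $j$.
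\end{proof}

\begin{thebibliography}{CKLW18}

\bibitem[ABD04]{ABD} T. Abe, G. Buhl and C. Dong, \emph{Rationality, regularity, and $C_2$-cofiniteness}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem[Ara12]{Ara12} T. Arakawa, \emph{A remark on the $C_2$-cofiniteness condition on vertex algebras}, Math. Z. 270 (2012).

\bibitem[Ara15]{Ara15} T. Arakawa, \emph{Rationality of $W$-algebras: principal nilpotent cases}, Ann. of Math. 182 (2015).

\bibitem[ALY14]{ALY} T. Arakawa, C. H. Lam and H. Yamada, \emph{Zhu's algebra, $C_2$-algebra and $C_2$-cofiniteness of parafermion vertex operator algebras}, Adv. Math. 264 (2014).

\bibitem[Bha97]{Bha} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem[BR97]{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem[BJ89]{BJ} D. Buchholz and P. Junglas, \emph{On the existence of equilibrium states in local quantum field theory}, Comm. Math. Phys. 121 (1989).

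\bibitem[CKLW18]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, \emph{From vertex operator algebras to conformal nets and back}, Mem. Amer. Math. Soc. 254 (2018).

\bibitem[Cas23]{Cas} S. Castellan, \emph{$\h$-Vertex algebras and chiralization of star products}, arXiv preprint (2023).

\bibitem[CS10]{CS} J. I. Cirac and G. Sierra, \emph{Infinite matrix product states, conformal field theory, and the Haldane--Shastry model}, Phys. Rev. B 81 (2010).

\bibitem[DSK06]{DSK} A. De Sole and V. G. Kac, \emph{Finite vs affine $W$-algebras}, Jpn. J. Math. 1 (2006).

\bibitem[DLM98]{DLM} C. Dong, H. Li and G. Mason, \emph{Twisted representations of vertex operator algebras}, Math. Ann. 310 (1998).

\bibitem[FFL11]{FFL} B. Feigin, E. Feigin and P. Littelmann, \emph{Zhu's algebras, $C_2$-algebras and abelian radicals}, J. Algebra 329 (2011).

\bibitem[FBZ04]{FBZ} E. Frenkel and D. Ben-Zvi, \emph{Vertex Algebras and Algebraic Curves}, 2nd ed., Amer. Math. Soc., 2004.

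\bibitem[GG09]{GG} M. R. Gaberdiel and T. Gannon, \emph{Zhu's algebra, the $C_2$ algebra, and twisted modules}, Contemp. Math. 497 (2009).

\bibitem[Hua05]{Hua} Y.-Z. Huang, \emph{Differential equations, duality and modular invariance}, Commun. Contemp. Math. 7 (2005).

\bibitem[KL00]{KL} G. R. Krause and T. H. Lenagan, \emph{Growth of Algebras and Gelfand--Kirillov Dimension}, revised ed., Amer. Math. Soc., 2000.

\bibitem[Li04]{Li04} H. Li, \emph{Vertex algebras and vertex Poisson algebras}, Commun. Contemp. Math. 6 (2004).

\bibitem[Li05]{Li05} H. Li, \emph{Abelianizing vertex algebras}, Comm. Math. Phys. 259 (2005).

\bibitem[SZ26]{SZ} B. Song and X. Zeng, \emph{Zhu's algebra and the $C_2$-algebra of a classically free vertex operator algebra}, arXiv:2606.14407 (2026).

\bibitem[Zhu96]{Zhu} Y. Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. 9 (1996).

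\end{thebibliography}

\end{document}
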